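\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setenumerate{label={\normalfont(\roman*)},itemsep=0pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sp}{\mathbb S}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}

\title{\textbf{Entire stable harmonic maps\\ from $\R^4$ into complex projective space}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Bernstein theorem for harmonic maps $\R^4\to\CP^n$: a stable map with
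quadratic energy growth and at most isolated singularities is rational for some
orthogonal complex structure. Up to symmetries, the only nonconstant minimizers
with at most isolated singularities are the Hopf cone and, if $n\geq2$, the
affine chart $\C^2\to\CP^2$.
\end{abstract}

\section{Introduction}

This paper is about entire solutions of the harmonic map system. Suppose that a
sequence of smooth harmonic maps of bounded energy, from a domain in $\R^d$ into
a compact manifold $N$, has gradients which blow up in the interior. Rescaling
produces a nonconstant harmonic map $u\colon\R^d\to N$ with
\[
  \int_{B_R}|du|^2\,dx\leq CR^{d-2},
\]
and $u$ is stable, or minimizing, if the original maps are. The \emph{Bernstein
problem} asks for a classification of these entire solutions.

For spheres of dimension at least three one has Liouville theorems when $d$ is
small \cite{SU}. The situation is different for $N=\CP^n$, which includes
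$\Sp^2=\CP^1$, because every holomorphic map is stable \cite{Li}. Here the
question is whether stability forces holomorphicity. The model is Micallef's
theorem \cite{Mi}, by which a complete oriented stable minimal surface in $\R^4$
with quadratic area growth is a complex curve. For maps into $\CP^n$, the closest
earlier results concern compact domains:
\begin{enumerate}
\item a stable harmonic map from a closed manifold is pseudo-horizontally weakly
conformal, by Chen \cite{Ch}; see also \cite{BBB} for maps from Riemann surfaces;
\item a smooth harmonic map $\Sp^3\to\CP^n$ whose $0$-homogeneous extension is
stable factors through the Hopf map. This is due to Gianocca, Guerra and Ziener
\cite[Theorem 6.5]{GGZ}, following Rivi\`ere's classification of maps
$\Sp^3\to\Sp^2$ of low index \cite{Ri}.
\end{enumerate}

We solve the Bernstein problem for $d=4$ and $N=\CP^n$, with no assumption of
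homogeneity or symmetry. We also allow point singularities. By a \emph{harmonic
map with isolated singularities} we mean a map
$u\in W^{1,2}_{\rm loc}(\R^4;\CP^n)$ which is smooth and harmonic outside a
closed discrete set, possibly empty.

\begin{theorem}\label{thm:rational}
Let $u\colon\R^4\to\CP^n$ be a stable harmonic map with isolated singularities,
and suppose that
\begin{equation}\label{eq:growth}
  \int_{B_R}|du|^2\,dx\leq CR^2\qquad\text{for all }R\geq1.
\end{equation}
Then, after an orthogonal change of coordinates in $\R^4=\C^2$,
\[
  u=[P_0:\cdots:P_n]
\]
for polynomials $P_a\in\C[z,w]$ with no common factor. Conversely, every such map
is a stable harmonic map with isolated singularities satisfying
\eqref{eq:growth}.
\end{theorem}

In fact only a part of the energy needs to be controlled. Let $I$ be the complex
structure of $\CP^n$. Given a constant orthogonal complex structure $J$ on $\R^4$,
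put $\bar\p_Ju:=\frac12(du+I\,du\,J)$. The next result characterizes all
holomorphic maps, including transcendental ones of arbitrary growth.

\begin{theorem}\label{thm:holo}
Let $u\colon\R^4\to\CP^n$ be a harmonic map with isolated singularities. The
following are equivalent:
\begin{enumerate}
\item $u$ is holomorphic, off its singular set, for some constant orthogonal
complex structure;
\item $u$ is stable and, for some constant orthogonal complex structure $J$,
\begin{equation}\label{eq:dbargrowth}
  \int_{B_R}|\bar\p_Ju|^2\,dx\leq CR^2\qquad\text{for all }R\geq1.
\end{equation}
\end{enumerate}
\end{theorem}

For minimizers no growth assumption is needed, and the list is very short.
Consider the maps
\begin{equation}\label{eq:models}
  u_0(z,w):=[z:w:0:\cdots:0],\qquad u_1(z,w):=[z:w:1:0:\cdots:0],
\end{equation}
the second being defined for $n\geq2$. The first is the cone over the Hopf map.
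It is minimizing by \cite{CG} for $n=1$ and by \cite{GGZ} for all $n$.

\begin{theorem}\label{thm:min}
Let $u\colon\R^4\to\CP^n$ be a nonconstant minimizing map with isolated
singularities. Then, up to a similarity of $\R^4$ and a unitary transformation of
$\CP^n$, either $u=u_0$, or $n\geq2$ and $u=u_1$. Moreover, $u_1$ is minimizing.
\end{theorem}

Thus smooth entire minimizers $\R^4\to\CP^n$ are constant if $n=1$, while for
$n\geq2$ there is exactly one nonconstant example. Its rescalings converge to
$u_0$, so they play the role of the Hardt--Simon smoothings of a minimizing
hypercone \cite{HS}. Returning to our starting point, we obtain:

\begin{corollary}\label{cor:bubble}
Let $v_k\colon B_1\subset\R^4\to\CP^n$ be smooth stable harmonic maps with
bounded energy, and suppose that $\sup_K|dv_k|\to\infty$ for some compact
$K\subset B_1$. Then there are points $x_k$ and radii $r_k\to0$ such that a
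subsequence of $v_k(x_k+r_k\,\cdot)$ converges smoothly on compact sets to a
nonconstant rational map. If the $v_k$ are minimizing, then $n\geq2$ and the limit
is $u_1$, up to symmetries.
\end{corollary}

\begin{remark}[Necessity of the hypotheses]
Stability cannot be dropped from Theorem \ref{thm:rational}: compose a linear
projection $\R^4\to\C\subset\Sp^2$ with a harmonic sphere in $\CP^2$ which is
neither holomorphic nor anti-holomorphic. Singular curves cannot be allowed: the
map $(x',x_4)\mapsto x'/|x'|\in\Sp^2$ is minimizing and satisfies
\eqref{eq:growth}, but it is not rational. The theorem also fails for the target
$\CP^1\times\CP^1$, as $(z,w)\mapsto(z,\bar z)$ shows.
\end{remark}

\medskip

We now describe the proofs. Theorem \ref{thm:holo} has an analytic step and a
geometric step. In the first we test the second variation with the fields
$I\,du(e_j)-du(Je_j)$. Rotating the Jacobi fields of translations by a complex
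structure is Micallef's idea \cite{Mi}. For harmonic maps on spheres it appears in
\cite{Ri}, and the curvature identity which we need for $\CP^n$ is the one in
\cite[Theorem 6.2]{GGZ}. In dimension four the growth \eqref{eq:dbargrowth} is
exactly critical for a logarithmic cutoff, both at infinity and at a singular
point. We conclude that $u$ is pseudo-horizontally weakly conformal.

In the second step we show that such a map is holomorphic. Wood \cite{Wo} proved
this for harmonic morphisms from $\R^4$ to a surface \emph{without critical
points}, by attaching to the map an integrable Hermitian structure; see also
\cite{BW}. Ville \cite{Vi} extended this structure across isolated critical
points, and across all critical points when the domain is compact. Our domain is
not compact, the critical set may be two-dimensional, and the map may have rank
four. We deal with this by complexifying. At a point where the Hermitian structure
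failed to extend, the map would be constant on the whole complex null cone, and no
nonconstant harmonic function behaves in this way. A Liouville theorem of Salamon
and Viaclovsky \cite{SV} completes the argument.

Theorem \ref{thm:min} combines Theorem \ref{thm:rational} with the two results of
\cite{GGZ} on the Hopf cone. The minimality of $u_1$ again rests on a logarithmic
cutoff: one can glue $u_1$ to $u_0$ at an arbitrarily small cost in energy.

\begin{remark}[Faster growth]
We do not know whether \eqref{eq:dbargrowth} follows from stability, that is,
whether every smooth stable harmonic map $\R^4\to\CP^n$ is holomorphic.
\end{remark}

\section{Preliminary results on harmonic maps into $\CP^n$}

\subsection{Notation and definitions}

We give $\CP^n$ the Fubini--Study metric $h$ of holomorphic sectional curvature
$1$. Its K\"ahler form $\omega$ pulls back to $2i\p\bar\p\log|Z|^2$ on
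$\C^{n+1}\setminus\{0\}$, and its curvature tensor satisfies
\begin{equation}\label{eq:curv}
  R(X,Y)Y=\tfrac14\big(|Y|^2X-h(X,Y)Y+3h(X,IY)IY\big).
\end{equation}
We write $E_U(u):=\frac12\int_U|du|^2\,dx$. A map is \emph{minimizing} if it
minimizes $E_B$, for every ball $B$, among $W^{1,2}$ maps with the same trace.

If $u$ is a harmonic map with isolated singularities, we denote the singular set
by $S$ and put $\Omega:=\R^4\setminus S$. This is a connected open set. Let
$(e_j)$ be the standard basis of $\R^4$ and $u_j:=du(e_j)$; a subscript $j$ or $k$
on $u$ always has this meaning. The Jacobi operator acts on sections of
$u^*T\CP^n$ over $\Omega$ by
\[
  L\phi:=\nabla^*\nabla\phi-\mathcal R\phi,\qquad
  \mathcal R\phi:=\sum_jR(\phi,u_j)u_j.
\]
We say that $u$ is \emph{stable} if
\[
  Q(\phi):=\int_\Omega\big(|\nabla\phi|^2-h(\mathcal R\phi,\phi)\big)\,dx\geq0
\]
for all smooth, or equivalently all Lipschitz, sections $\phi$ with compact
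support in $\Omega$. Minimizing maps are stable.

\subsection{Logarithmic cutoffs}

\begin{lemma}\label{lem:cutoff}
Let $0<a<b$ with $b/a\geq2$, and let $\nu$ be a measure with
$\nu(B_r(p))\leq Cr^2$ for $a\leq r\leq2b$. Let $f$ equal $1$ on $B_a(p)$, vanish
outside $B_b(p)$, and be affine in $\log|x-p|$ in between. Then
\[
  \int_{B_b(p)\setminus B_a(p)}|\nabla f|^2\,d\nu\leq\frac{C'}{\log(b/a)},
\]
where $C'$ depends only on $C$.
\end{lemma}

\begin{proof}
On the annulus, $|\nabla f|=(|x-p|\log(b/a))^{-1}$. The annulus is covered by at
most $2\log_2(b/a)$ dyadic annuli, and the integral of $|x-p|^{-2}$ over each of
them is at most $4C$.
\end{proof}

The hypothesis of the lemma holds automatically near a singular point, by the
usual monotonicity argument.

\begin{lemma}\label{lem:mono}
Let $u$ be a harmonic map with isolated singularities and $p\in S$. Then
$\int_{B_r(p)}|du|^2\leq C_pr^2$ for all small $r$.
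\end{lemma}

\begin{proof}
Take $p=0$, and $r$ so small that $\overline{B_r}\cap S=\{0\}$. On $\Omega$,
harmonicity gives
\[
  \sum_j\p_j\big(x_j|du|^2-2h(du(x),u_j)\big)=2|du|^2.
\]
Integrate over $B_r\setminus B_\e$. The inner boundary term is at most
$3\e\int_{\p B_\e}|du|^2$ in absolute value. This tends to zero along a sequence
$\e\to0$, because $du\in L^2_{\rm loc}$. Hence
$2\int_{B_r}|du|^2\leq r\int_{\p B_r}|du|^2$, so $r^{-2}\int_{B_r}|du|^2$ is
nondecreasing.
\end{proof}

\subsection{The energy of holomorphic maps}

Let $\omega_0$ be the K\"ahler form of $\C^2$, and let $\bar\p$ refer to its
standard complex structure. Every smooth map $v$ from an open subset of $\C^2$ to
$\CP^n$ satisfies Lichnerowicz's identity \cite{Li}
\begin{equation}\label{eq:lich}
  \tfrac12|dv|^2\,dx=v^*\omega\wedge\omega_0+|\bar\p v|^2\,dx.
\end{equation}
By Stokes' theorem, the integral of the first term on the right does not change
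under smooth compactly supported deformations. So holomorphic maps are harmonic
and stable.

By Levi's extension theorem, a holomorphic map $u\colon\C^2\setminus S\to\CP^n$,
with $S$ closed and discrete, is meromorphic on $\C^2$. It can therefore be
written as $u=[F]$, where $F=(F_0,\dots,F_n)$ is entire and has a discrete zero
set. Conversely, for any such $F$, the function $\log|F|^2$ is plurisubharmonic.
Its Laplacian is a locally finite measure with no atoms, and by \eqref{eq:lich} it
equals $\frac12|du|^2\,dx$. Thus $u\in W^{1,2}_{\rm loc}$ and
\begin{equation}\label{eq:jensen}
  E_{B_R}(u)=2\pi^2R^3m'(R),\qquad
  m(R):=\frac1{2\pi^2}\int_{\Sp^3}\log|F(R\xi)|^2\,d\xi .
\end{equation}

\begin{lemma}\label{lem:degree}
The map $u=[F]$ satisfies \eqref{eq:growth} if and only if it is rational. If
$u=[P_0:\cdots:P_n]$, where the polynomials $P_a$ have no common factor and their
largest degree is $\ell$, then
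\[
  \lim_{R\to\infty}R^{-2}E_{B_R}(u)=4\pi^2\ell.
\]
\end{lemma}

\begin{proof}
Up to normalization, $m(R)-m(1)$ is the Nevanlinna order function of $u$. If
\eqref{eq:growth} holds, this function is $O(\log R)$ by \eqref{eq:jensen}, and a
meromorphic map with this property is rational \cite{GK}.

Now let $F=(P_0,\dots,P_n)$. The zero set of $F$ is finite, and
$m(R)\leq2\ell\log R+O(1)$. Choose $P_a$ of degree $\ell$, with leading
homogeneous part $P_a^*$. Jensen's formula on the complex line through $\xi$ gives
\[
  \frac1{2\pi}\int_0^{2\pi}\log|P_a(Re^{i\theta}\xi)|\,d\theta
  \geq\ell\log R+\log|P_a^*(\xi)|.
\]
Averaging over $\xi\in\Sp^3$, we get $m(R)=2\ell\log R+O(1)$. Since $m$ is convex
in $\log R$, it follows that $Rm'(R)\to2\ell$. Now apply \eqref{eq:jensen}.
\end{proof}

\section{Pseudo-horizontally weakly conformal maps $\R^4\to\CP^n$}

Let $A:=du\,du^*$, so that $AX=\sum_jh(X,u_j)u_j$, and write
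\[
  A=A_++A_-,\qquad A_\pm:=\tfrac12(A\mp IAI).
\]
Both parts are symmetric. The first commutes with $I$ and the second anticommutes
with it. The map $u$ is \emph{pseudo-horizontally weakly conformal} if $A_-=0$.
This section is devoted to the following statement, which involves neither
stability nor growth.

\begin{proposition}\label{prop:phwc}
Let $u\colon\R^4\to\CP^n$ be a harmonic map with isolated singularities, and
suppose that $A_-=0$ on $\Omega$. Then $u$ is holomorphic on $\Omega$ for a
constant orthogonal complex structure.
\end{proposition}

We may assume that $u$ is nonconstant. Let $u^1,\dots,u^n$ be its components in an
affine chart of $\CP^n$, and let a dot denote the complex bilinear extension of the
Euclidean product. The condition $A_-=0$ says that the tensor
$\sum_ju_j\otimes u_j$ is $I$-invariant. So it is annihilated by any pair of
$(1,0)$-forms, that is, $\nabla u^a\cdot\nabla u^b=0$. The target is K\"ahler, so
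the harmonic map equation reads
$\Delta u^a+\Gamma^a_{bc}\nabla u^b\cdot\nabla u^c=0$. Therefore
\begin{equation}\label{eq:system}
  \Delta u^a=0,\qquad\nabla u^a\cdot\nabla u^b=0
  \qquad\text{in every affine chart.}
\end{equation}
In particular $u$ is real-analytic on $\Omega$.

\subsection{Isotropic planes}

An orthogonal complex structure on $\R^4$ is determined by its $(0,1)$-space. This
gives a bijection with the totally isotropic planes $\Pi\subset\C^4$, on which
$\mathrm O(4)$ acts transitively. On $\C^4\supset\R^4$ we use the coordinates
\[
  z=x_1+ix_2,\quad\tilde z=x_1-ix_2,\quad w=x_3+ix_4,\quad\tilde w=x_3-ix_4.
\]
The isotropic planes form two families, one for each orientation. One of them
consists of
\[
  \Pi_c:=\spn\{\p_{\tilde z}+c\,\p_w,\ \p_{\tilde w}-c\,\p_z\}\quad(c\in\C),
  \qquad\Pi_\infty:=\spn\{\p_z,\p_w\}.
\]
The union of the $\Pi_c$ with $c\in\C$ is dense in the null cone
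$\{z\tilde z+w\tilde w=0\}$. Given a function $\mu$, we put
\[
  X_1:=\p_{\tilde z}+\mu\,\p_w,\qquad X_2:=\p_{\tilde w}-\mu\,\p_z.
\]
The case of rank one in the next lemma is due to Wood \cite{Wo}. We include a
direct proof.

\begin{lemma}\label{lem:local}
After an orthogonal change of coordinates, there are a ball $U\subset\Omega$,
mapped by $u$ into an affine chart, and a real-analytic function
$\mu\colon U\to\C$ such that
\begin{equation}\label{eq:twistor}
  X_1g=X_2g=0\qquad\text{for }g=u^1,\dots,u^n\text{ and for }g=\mu.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:system}, the gradients $\nabla u^a$ span an isotropic subspace, whose
dimension is at most two. Choose a small ball $U$ on which this dimension is
constant and positive, and on which one component $f$ has $\nabla f\neq0$. Let
$H^a$ be the Hessian of $u^a$, and $H$ that of $f$. We claim that on $U$ there is
an analytic field of isotropic planes $\Pi$ such that
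\begin{equation}\label{eq:claim}
  \nabla u^a\in\Pi\ \text{ for all }a,\qquad H|_{\Pi\times\Pi}=0.
\end{equation}
Differentiating \eqref{eq:system} gives
\begin{equation}\label{eq:hess}
  H^a(\nabla u^b,\cdot)+H^b(\nabla u^a,\cdot)=0.
\end{equation}

Suppose first that the gradients span a plane, and call it $\Pi$. The quantity
$H^a(\nabla u^b,\nabla u^c)$ is symmetric in $b,c$ and, by \eqref{eq:hess}, skew
in $a,b$. Hence it vanishes, which proves \eqref{eq:claim}.

Suppose now that the gradients span a line. By \eqref{eq:system} and
\eqref{eq:hess},
\[
  H(\nabla f,\cdot)=0,\qquad\tr H=0,\qquad
  \tr H^2=\tfrac12\Delta(\nabla f\cdot\nabla f)=0.
\]
After shrinking $U$, complete $\nabla f$ to an analytic frame
$(\nabla f,\eta,\xi_+,\xi_-)$ with $\nabla f\cdot\eta=\xi_+\cdot\xi_-=1$ and all
other products zero. In this frame,
\[
  \tr H=2H(\xi_+,\xi_-),\qquad
  \tr H^2=2H(\xi_+,\xi_+)H(\xi_-,\xi_-)+2H(\xi_+,\xi_-)^2.
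\]
So $H(\xi_+,\xi_+)H(\xi_-,\xi_-)=0$. By analyticity one factor vanishes
identically, and the corresponding plane $\Pi=\spn\{\nabla f,\xi_\pm\}$ satisfies
\eqref{eq:claim}.

Change coordinates so that $\Pi=\Pi_0$ at the centre of $U$. After shrinking $U$
again, $\Pi=\Pi_\mu$ for an analytic function $\mu\colon U\to\C$. Since $\Pi$ is
isotropic and contains $\nabla u^a$, we have $X_1u^a=X_2u^a=0$. Differentiating
$X_1f=X_2f=0$ in a direction $Y\in\Pi$ gives
\[
  H(Y,X_1)+(Y\mu)f_w=0,\qquad H(Y,X_2)-(Y\mu)f_z=0.
\]
The Hessian terms vanish by \eqref{eq:claim}. Moreover $(f_z,f_w)\neq0$, since
otherwise $X_1f=X_2f=0$ would give $df=0$. Hence $Y\mu=0$.
\end{proof}

\subsection{Extension across the critical set}

Call a function \emph{meromorphic on $\Omega$} if it is locally a quotient of two
complex-valued real-analytic functions. At each $p\in\Omega$ it defines a germ of
a meromorphic function on $\C^4$. Since $\Omega$ is connected, such a function is
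zero as soon as it vanishes on a nonempty open set.

The functions $u^a$ of Lemma \ref{lem:local} are ratios of homogeneous coordinates
of $u$, so they are meromorphic on $\Omega$. On $U$ we have
$\mu=-f_{\tilde z}/f_w$ or $\mu=f_{\tilde w}/f_z$, whichever has a nonzero
denominator. So $\mu$ extends meromorphically to $\Omega$, and \eqref{eq:twistor}
holds on all of $\Omega$ as an identity between meromorphic functions. Taking
ratios, it also holds for the components of $u$ in any other affine chart.

\begin{lemma}\label{lem:extend}
The function $\mu$ has no point of indeterminacy in $\Omega$. Hence it defines a
real-analytic map $\Omega\to\C\cup\{\infty\}$.
\end{lemma}

\begin{proof}
Fix $p\in\Omega$ and write $\mu=\alpha/\beta$, with $\alpha,\beta$ coprime
holomorphic germs at $p\in\C^4$. Suppose that $\alpha(p)=\beta(p)=0$. In an affine
chart around $u(p)$, choose a nonconstant component $g$ of $u$. Let
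$\mathcal B\subset\C^4$ be a ball centred at $p$ on which $\alpha,\beta,g$ are
holomorphic and $\{\alpha=\beta=0\}$ has codimension two.

Fix $c\in\C$. The set $\{\alpha=c\beta\}$ is a complex hypersurface through $p$.
Therefore there are points $p_k\in\mathcal B$ with
\[
  p_k\to p,\qquad\beta(p_k)\neq0,\qquad\mu(p_k)=c.
\]
Take a constant vector
$Y=s_1(\p_{\tilde z}+c\p_w)+s_2(\p_{\tilde w}-c\p_z)\in\Pi_c$, and put
$\varphi(t):=\mu(p_k+tY)-c$ for small $t\in\C$. Since $X_1\mu=X_2\mu=0$,
\[
  \varphi'=d\mu(Y-s_1X_1-s_2X_2)=-(s_1\mu_w-s_2\mu_z)\,\varphi,
  \qquad\varphi(0)=0.
\]
So $\varphi=0$. Thus $\mu=c$ on the plane $p_k+\Pi_c$ near $p_k$, and there
$X_1,X_2$ span $\Pi_c$. By \eqref{eq:twistor}, $g$ is constant on this plane near
$p_k$. As $g$ is holomorphic on $\mathcal B$, it is constant on the convex set
$(p_k+\Pi_c)\cap\mathcal B$. Letting $k\to\infty$, we find
\[
  g=g(p)\qquad\text{on }(p+\Pi_c)\cap\mathcal B,\quad\text{for every }c\in\C.
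\]

Let $P$ be the lowest nonzero homogeneous term in the Taylor series of $g-g(p)$.
It vanishes on every $\Pi_c$, hence on the null cone. So it is divisible by the
irreducible polynomial $x\cdot x$. But $P$ is harmonic by \eqref{eq:system}, and a
nonzero harmonic polynomial is never divisible by $x\cdot x$. This is a
contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:phwc}}

We use the following result, which for $\Lambda=\emptyset$ goes back to \cite{Wo}.

\begin{theorem}[{\cite{SV}}]\label{thm:SV}
Let $\Lambda\subset\R^4$ be closed with $\mathcal H^1(\Lambda)=0$. Every
integrable orthogonal complex structure of class $C^1$ on $\R^4\setminus\Lambda$
is the pullback of a constant one by a conformal transformation of
$\R^4\cup\{\infty\}$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:phwc}]
By Lemma \ref{lem:extend}, the planes $\Pi_{\mu(x)}$ are the $(0,1)$-spaces of a
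real-analytic orthogonal almost complex structure $\mathcal J$ on $\Omega$. On the
dense set where $\mu$ is finite, \eqref{eq:twistor} shows that $u$ is
$\mathcal J$-holomorphic and that
\[
  [X_1,X_2]=-(X_1\mu)\p_z-(X_2\mu)\p_w=0.
\]
By continuity, $\mathcal J$ is integrable and $du\,\mathcal J=I\,du$ on all of
$\Omega$.

If $\mathcal J$ is constant, we are done. Otherwise we apply Theorem
\ref{thm:SV}. After a translation, $\mathcal J$ is the pullback of a constant
structure $J_0$ by the inversion $\sigma(x)=x/|x|^2$. That is,
$\mathcal J=T_xJ_0T_x$, where $T_x$ is the reflection in $x^\perp$.

For each local component $u^a$, the function $u^a\circ\sigma$ is
$J_0$-holomorphic, hence harmonic. So its Kelvin transform $|x|^{-2}u^a$ is
harmonic. The functions $u^a$ and $|x|^{-2}$ are harmonic too, and the product
rule gives $x\cdot\nabla u^a=0$. Therefore $du\,T_x=du$, and
\[
  du\,J_0=du\,T_xJ_0=du\,\mathcal JT_x=I\,du\,T_x=I\,du.
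\]
Thus $u$ is $J_0$-holomorphic.
\end{proof}

\section{Stable maps $\R^4\to\CP^n$}

\subsection{The stability inequality}

\begin{lemma}\label{lem:stab}
Let $u$ be a stable harmonic map with isolated singularities, and let $J$ be a
constant orthogonal complex structure. For every Lipschitz function $f$ with
compact support in $\Omega$,
\begin{equation}\label{eq:stab}
  \int f^2|A_-|^2\,dx\leq2\int|\nabla f|^2|\bar\p_Ju|^2\,dx.
\end{equation}
\end{lemma}

\begin{proof}
We first compute $L(Iu_j)$, as in \cite[Theorem 6.2]{GGZ}. By \eqref{eq:curv},
\[
  \mathcal R=\tfrac14\big(|du|^2-A-3IAI\big)
  =\tfrac14|du|^2+\tfrac12A_+-A_-.
\]
Translations preserve the harmonic map equation, so $Lu_j=0$. Since $I$ is
parallel,
\[
  L(Iu_j)=I\mathcal Ru_j-\mathcal RIu_j=-2IA_-u_j.
\]
Now put
\[
  \psi_j:=Iu_j-du(Je_j)=2I\,\bar\p_Ju(e_j).
\]
The field $du(Je_j)$ is a constant linear combination of the $u_k$, so
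$L\psi_j=-2IA_-u_j$ as well. The endomorphism $IA_-$ is symmetric and $J$ is skew,
so $\sum_jh(IA_-u_j,du(Je_j))=0$. Hence
\[
  \sum_jh(L\psi_j,\psi_j)=-2\sum_jh(A_-u_j,u_j)=-2\tr(A_-A)=-2|A_-|^2.
\]
In the last step we used that $A_-A_+$ anticommutes with $I$ and so has zero
trace. An integration by parts gives
\[
  Q(f\psi_j)=\int\big(|\nabla f|^2|\psi_j|^2+f^2h(L\psi_j,\psi_j)\big)\,dx.
\]
Each of these numbers is nonnegative, and $\sum_j|\psi_j|^2=4|\bar\p_Ju|^2$.
Summing over $j$ proves \eqref{eq:stab}.
\end{proof}

\subsection{Proof of Theorems \ref{thm:rational} and \ref{thm:holo}}

\begin{proof}[Proof of Theorem \ref{thm:holo}]
That (i) implies (ii) follows from \eqref{eq:lich}. Assume (ii), and let
$\nu:=|\bar\p_Ju|^2\,dx$. Note that $\nu\leq|du|^2\,dx$.

For $R\geq2$, let $f_R$ be the function of Lemma \ref{lem:cutoff} with $p=0$,
$a=R$ and $b=R^2$. Its support contains finitely many points $p\in S$. For each of
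them let $g_{p,\e}$ be the function of Lemma \ref{lem:cutoff} with $a=\e^2$ and
$b=\e$. For small $\e$, the function
\[
  f:=f_R\prod_p(1-g_{p,\e})
\]
has compact support in $\Omega$, and the supports of the $g_{p,\e}$ are disjoint.
By \eqref{eq:dbargrowth} and Lemmas \ref{lem:cutoff}, \ref{lem:mono} and
\ref{lem:stab},
\[
  \int f^2|A_-|^2\,dx\leq\frac{C_1}{\log R}+\frac{C_2(R)}{|\log\e|},
\]
with $C_1$ independent of $R$ and $\e$. Let $\e\to0$ and then $R\to\infty$. By
Fatou's lemma, $A_-=0$ on $\Omega$. Proposition \ref{prop:phwc} now gives (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
Since $|\bar\p_Ju|\leq|du|$, the bound \eqref{eq:growth} implies
\eqref{eq:dbargrowth} for every $J$. By Theorem \ref{thm:holo}, $u$ is holomorphic
on $\Omega$ after an orthogonal change of coordinates. By Lemma \ref{lem:degree}
it is rational. Conversely, polynomials in two variables with no common factor
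have finitely many common zeros. So the converse follows from \eqref{eq:lich} and
Lemma \ref{lem:degree}.
\end{proof}

\section{Minimizing maps $\R^4\to\CP^n$}

We need two general facts about minimizers. Since $\CP^n$ is simply connected, a
minimizing map satisfies \eqref{eq:growth} with a constant depending only on $n$
\cite[\S6]{HL}. Also, a sequence of minimizing maps with locally bounded energy has
a subsequence which converges strongly in $W^{1,2}_{\rm loc}$ to a minimizing map
\cite{Lu}. We also use the following result.

\begin{theorem}[{\cite[Theorems 1.2 and 1.3]{GGZ}}]\label{thm:GGZ}
The map $u_0$ of \eqref{eq:models} is minimizing. Every nonconstant
$0$-homogeneous minimizing map $\R^4\to\CP^n$ which is smooth away from the origin
equals $u_0$, up to an orthogonal transformation of $\R^4$ and a unitary
transformation of $\CP^n$.
\end{theorem}

\subsection{Minimality of the affine chart}

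\begin{proposition}\label{prop:chart}
For $n\geq2$, the map $u_1$ is minimizing.
\end{proposition}

\begin{proof}
Fix a smooth function $\eta\colon\R\to[0,1]$ which equals $1$ near
$(-\infty,1]$ and $0$ near $[2,\infty)$. For $R\geq2$, put
\[
  \chi(x):=\eta\Big(\frac{\log|x|}{\log R}\Big),\qquad
  G:=(z,w,\chi,0,\dots,0),\qquad v_R:=[G].
\]
The map $v_R$ is smooth. It equals $u_1$ on $B_R$ and $u_0$ near and outside
$\p B_{R^2}$.

On $\C^{n+1}\setminus\{0\}$ the pullback of $\omega$ is $d\theta$, where
$\theta:=2i\bar\p\log|Z|^2$ satisfies $|\theta|\leq C/|Z|$. Apply Stokes' theorem
to $G^*\theta\wedge\omega_0$ on $B_{R^2}$. Apply it also, on
$B_{R^2}\setminus B_\e$, to the corresponding form for the lift
$(z,w,0,\dots,0)$ of $u_0$. The terms on $\p B_{R^2}$ agree, and the term on
$\p B_\e$ is $O(\e^2)$. Hence
\[
  \int_{B_{R^2}}v_R^*\omega\wedge\omega_0
  =\int_{B_{R^2}}u_0^*\omega\wedge\omega_0=E_{B_{R^2}}(u_0).
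\]
The only component of $G$ which is not holomorphic is $\chi$, and $|G|\geq|x|$. So
$\bar\p v_R$ is supported in $B_{R^2}\setminus B_R$, where
\[
  |\bar\p v_R|\leq\frac{C|\nabla\chi|}{|x|}\leq\frac{C}{|x|^2\log R}.
\]
By \eqref{eq:lich}, we obtain
\begin{equation}\label{eq:glue}
  E_{B_{R^2}}(v_R)\leq E_{B_{R^2}}(u_0)+\frac{C}{\log R}.
\end{equation}

Now let $B$ be a ball, and let $v\in W^{1,2}(B;\CP^n)$ have the same trace as
$u_1$. Take $R$ so large that $B\subset B_R$. Replacing $v_R$ by $v$ on $B$ gives
a competitor for $u_0$ in $B_{R^2}$. By Theorem \ref{thm:GGZ} and
\eqref{eq:glue},
\[
  E_{B_{R^2}}(u_0)\leq E_{B_{R^2}}(u_0)+\frac{C}{\log R}+E_B(v)-E_B(u_1).
\]
Letting $R\to\infty$ gives $E_B(u_1)\leq E_B(v)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:min} and Corollary \ref{cor:bubble}}

\begin{proof}[Proof of Theorem \ref{thm:min}]
By Proposition \ref{prop:chart}, only the classification remains. The map $u$ is
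stable and satisfies \eqref{eq:growth}. By Theorem \ref{thm:rational} we may assume
that $u=[P]$, where $P=(P_0,\dots,P_n)$ has no common factor and has degree
$\ell\geq1$.

Let $P^*$ be the homogeneous part of $P$ of degree $\ell$. Dividing it by the
greatest common divisor of its components, we get a homogeneous tuple $\tilde P$,
of degree $\ell'\leq\ell$, with no zeros in $\C^2\setminus\{0\}$. As $R\to\infty$,
the maps $u(R\,\cdot)$ converge almost everywhere to $\hat u:=[\tilde P]$. By the
compactness theorem for minimizers, the convergence is strong in
$W^{1,2}_{\rm loc}$ and $\hat u$ is minimizing. Lemma \ref{lem:degree} gives
\[
  4\pi^2\ell=\lim_{R\to\infty}E_{B_1}(u(R\,\cdot))=E_{B_1}(\hat u)=4\pi^2\ell'.
\]
So $\hat u$ is nonconstant, and it is smooth away from the origin. By Theorem
\ref{thm:GGZ}, $|d\hat u|^2=|du_0|^2=8/|x|^2$. In particular $\ell=\ell'=1$.

We can therefore write $P(\zeta)=M\zeta+b$ for $\zeta\in\C^2$, where
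$M\colon\C^2\to\C^{n+1}$ is linear and injective. Then $\hat u=[M\zeta]$, and
\[
  \frac4{|\zeta|^2}=\frac12|d\hat u|^2=\Delta\log|M\zeta|^2
  =\frac{4|\zeta|^2\det(M^*M)}{|M\zeta|^4}.
\]
Hence $|M\zeta|$ is constant on $\Sp^3$. After dividing $P$ by a constant, $M$ is
an isometry onto its image. A translation of $\zeta$ makes $b$ orthogonal to this
image. If $b=0$, then $u=u_0$ up to a unitary transformation. If $b\neq0$, then
$n\geq2$. A dilation makes $|b|=1$, and then $u=u_1$ up to a unitary
transformation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bubble}]
Choose $s<1$ with $K\subset B_s$. Let $x_k$ maximize $(s-|x|)|dv_k(x)|$ on
$\overline{B_s}$, and put $r_k:=1/|dv_k(x_k)|$. Then
$R_k:=(s-|x_k|)/(2r_k)\to\infty$. The rescaled maps have gradient at most $2$ on
$B_{R_k}$, and gradient of norm $1$ at the origin. By elliptic estimates, a
subsequence converges smoothly on compact sets to a nonconstant harmonic map
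$u\colon\R^4\to\CP^n$. Stability passes to the limit, and the monotonicity formula
for $v_k$ gives \eqref{eq:growth}. So $u$ is rational by Theorem
\ref{thm:rational}. If the $v_k$ are minimizing then so is $u$. Since $u$ is
smooth, Theorem \ref{thm:min} identifies it with $u_1$.
\end{proof}

\end{document}
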